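\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\QD}{\widetilde{\mathcal{Q}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}

\title{The Kolmogorov--Rogozin inequality for arbitrary convex sets\\ and a question of Jones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a random vector $X$ and a set $K$ put $\QQ_K(X)=\sup_x\pr(X\in K+x)$. We prove that a sum $S_n=X_1+\cdots+X_n$ of independent random vectors satisfies
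$$\QQ_K(S_n)\le 22\Big(\sum_{i=1}^n\big(1-\QQ_K(X_i)\big)\Big)^{-1/2}$$
for every convex set $K$, in any finite or infinite dimension. Kesten's refinement for small concentrations holds up to a logarithmic factor, and some power of the logarithm is necessary. For the concentration function of Leader and Radcliffe, which is defined through diameters, we prove Kesten's inequality in every separable normed space with no logarithm. Thus the sharp one-dimensional bound holds in all these spaces, for all $n$ and all individual concentrations, up to an absolute factor. This factor cannot be less than $4/3$, which gives a negative answer to a question asked by Jones in 1978.
\end{abstract}

\section{Introduction}

Let $\V$ be a real separable normed space. The concentration function of a random vector $X$ in $\V$ with respect to a set $K\subset\V$ is
$$\QQ_K(X)=\sup_{x\in\V}\pr(X\in K+x).$$
When $K$ is a ball this is L\'evy's concentration function. Throughout, sets are Borel, $X_1,\ldots,X_n$ are independent, $S_n$ is their sum, and $C,C_1,\ldots$ are absolute constants. The basic result on the real line is due to Kolmogorov \cite{Kol} and Rogozin \cite{Rog}.

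\begin{theorem}[Kolmogorov--Rogozin]\label{KR}
If $K\subset\R$ is an interval and $\QQ_K(X_i)\le\alpha_i\le1$, then $\QQ_K(S_n)\le C\big(\sum_i(1-\alpha_i)\big)^{-1/2}$.
\end{theorem}

Kesten \cite{Kes} found the right dependence on small $\alpha_i$. We use his name for the following form of the bound (see also \cite{MR}):
\begin{equation}\label{kesten}
\QQ_K(S_n)\le C\Big(\sum_{i=1}^n\frac{1-\alpha_i}{\alpha_i^2}\Big)^{-1/2}.
\end{equation}
The exact worst case was determined by Leader and Radcliffe \cite{LR} for $\alpha_i=1/k$ and by Ju\v skevi\v cius \cite{Jus} in general.

Multidimensional versions of Theorem \ref{KR} go back to Sazonov \cite{Saz}, Esseen \cite{Ess} and Enger \cite{Eng}. For general convex sets their constants depend on the dimension. The dimension-free results known to us need more structure. Siegel \cite{Sie} and Ananjevskii and Miroshnikov \cite{AM} proved inequalities of Kolmogorov--Rogozin and Kesten type for balls in a Hilbert space. Kleitman \cite{Kle} treated two-point distributions, and Kanter \cite{Kan} treated symmetric distributions and symmetric convex sets.

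The last two arguments require pairs of values of $X_i$ that do not fit in a common translate of $K$. Such pairs need not exist even if $\QQ_K(X_i)$ is tiny: consider the vertices of a regular simplex with unit edges and a Euclidean ball of radius $1/2$. Shrinking $K$ is not an option either. If $K$ is the closed unit ball of $\ell_\infty^n$ and $X_i=\pm e_i$ with equal probabilities, then $\QQ_{tK}(X_i)=1/2$ for all $0<t<1$, whereas $\QQ_K(S_n)=1$.

Our main result is that convexity alone suffices.

\begin{theorem}\label{main}
For every convex set $K\subset\V$ we have
$$\QQ_K(S_n)\le 22\Big(\sum_{i=1}^n\big(1-\QQ_K(X_i)\big)\Big)^{-1/2}.$$
\end{theorem}

In particular, the Kolmogorov--Rogozin inequality holds for L\'evy's concentration function in every separable Banach space. For small concentrations we obtain Kesten's rate $\alpha/\sqrt n$ up to a logarithm.

\begin{theorem}\label{small}
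If $K\subset\V$ is convex and $\QQ_K(X_i)\le\alpha\in(0,1/2]$ for all $i$, then
$$\QQ_K(S_n)\le C\alpha\sqrt{\frac{\log(1/\alpha)}{n}}.$$
\end{theorem}

Leader and Radcliffe measured concentration in a normed space by
$$\QD(X)=\sup\{\pr(X\in K):\ \diam K<1\},$$
or, equivalently, by the supremum over open sets of diameter at most $1$. For $\alpha\in[\frac1{k+1},\frac1k]$ let $T(\alpha)$ be the real random variable whose law is a mixture of the uniform laws on the centred progressions of difference $1$ with $k$ and $k+1$ terms, with weights chosen so that $\QD(T(\alpha))=\alpha$. In this normalization the theorem of \cite{Jus} says that real variables with $\QD(X_i)\le\alpha_i$ satisfy
\begin{equation}\label{sharp}
\QD(S_n)\le\QD\big(T_1(\alpha_1)+\cdots+T_n(\alpha_n)\big),
\end{equation}
where the $T_i(\alpha_i)$ are independent.

Jones \cite[Section 4, Question 1]{Jon} asked whether \eqref{sharp} holds in Banach spaces when each $X_i$ is uniform on $k>3$ points at mutual distances at least $1$. Leader and Radcliffe conjectured \eqref{sharp} in all normed spaces for $\alpha_i=1/2$. Ju\v skevi\v cius and Kurauskas \cite{JK} proved \eqref{sharp} up to a factor $1+o(1)$ in each fixed finite-dimensional space, under growth conditions on the $\alpha_i$ and with an error term depending on the space. They also showed that \eqref{sharp} can fail for $\alpha_i=3/8$, and left open the case where all $1/\alpha_i$ are integers. The next bound is uniform in the space, in $n$ and in the $\alpha_i$.

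\begin{theorem}\label{diam}
If $\QD(X_i)\le\alpha_i\in(0,1]$ for all $i$, then
$$\QD(S_n)\le C\Big(\sum_{i=1}^n\frac{1-\alpha_i}{\alpha_i^2}\Big)^{-1/2}.$$
\end{theorem}

\begin{corollary}\label{cor}
Inequality \eqref{sharp} holds in every separable normed space, for all $n$ and all $\alpha_i\in(0,1]$, once its right-hand side is multiplied by an absolute constant.
\end{corollary}

Neither this constant nor the logarithm in Theorem \ref{small} can be removed.

\begin{theorem}\label{examples}
\begin{enumerate}
\item[(i)] Let $k+1\ge5$ be prime. In some finite-dimensional normed space there are independent $X_1,X_2,X_3$, each uniform on $k$ points at mutual distances at least $1$, with
$$\QD(S_3)\ge\frac{k^2-k+1}{k^3}>\frac3{4k}=\QD\big(T_1(1/k)+T_2(1/k)+T_3(1/k)\big).$$
\item[(ii)] For every $n\ge2$ there are a number $\alpha\in[e^{-Cn^4},1/2]$, a finite-dimensional normed space with unit ball $K$, and independent $X_1,\ldots,X_n$ with $\QQ_K(X_i)\le\alpha$ and $\QQ_K(S_n)\ge\alpha/2$.
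\end{enumerate}
\end{theorem}

Part (i) answers Jones's question negatively, already for $k=4$, and shows that the constant in Corollary \ref{cor} is at least $4/3$. By part (ii), inequality \eqref{kesten} is false for balls in general normed spaces, and the exponent of the logarithm in Theorem \ref{small} cannot be taken below $1/8$.

\medskip
\noindent\textbf{Remark.} We do not settle the exact conjecture of Leader and Radcliffe for $\alpha_i=1/2$, and we have not tried to optimize constants.
\medskip

Section 2 describes the method. Theorem \ref{main} is proved in Sections 3 and 4, and the bounds of Kesten type in Sections 5 and 6. Section 7 contains the examples and an open problem. A routine coupling lemma is left to the Appendix.

\section{Outline of the proofs}

\begin{enumerate}
\item Two independent samples of each summand span a random parallelepiped. We show that a convex set is exponentially unlikely to contain $7/8$ of its vertices.
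\item We resample half of the summands and apply the Cauchy--Schwarz inequality, as in the decoupling argument of \cite{CTV}. Given the parallelepiped, this leaves a sum with random signs and a \emph{symmetric} convex set. Step 1 supplies the distant pairs that Kleitman's theorem needs.
\item The result is a recursion of the form $\QQ_K(S_n)^2\le Cn^{-1/2}\QQ_K(S_{n/2})$. The last factor is present because, by convexity, the centre of the parallelepiped also lies in $K$. It makes up for the loss in the Cauchy--Schwarz inequality.
\item For Kesten's factor we merge summands into groups so as to maximize a certain potential. At the maximum there is a single half-space on which nearly all groups have large influence, and Bessel's inequality bounds the potential.
\end{enumerate}

For $R\subset[n]$ write $S_R=\sum_{i\in R}X_i$. Adding an independent summand cannot increase $\QQ_K$ or $\QD$, and we use this without comment. The only non-elementary result that we need is the following.

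\begin{theorem}[Kleitman \cite{Kle}; see also \cite{Bol}]\label{kleitman}
Let $y_1,\ldots,y_N$ be vectors of norm at least $1/2$ in a normed space, and let $\eps_j$ be independent uniform signs. Then
$$\QD\Big(\sum_j\eps_jy_j\Big)\le2^{-N}\binom N{\lfloor N/2\rfloor}\le(N+1)^{-1/2}.$$
\end{theorem}

We shall choose norms by means of a simple observation.

\begin{lemma}\label{norm}
Let $D$ be a finite non-empty subset of a finite-dimensional space, and suppose that $w_1,\ldots,w_N\notin\conv D-\conv D$. Then there is a norm for which $\diam D<1$ and all $\|w_j\|\ge1$. The hypothesis holds if $D$ lies in a convex set $L=-L$ and $w_j/2\notin L$ for all $j$.
\end{lemma}

\begin{proof}
Take a small Euclidean neighbourhood of the compact set $\conv D-\conv D$ as the open unit ball. For the last claim note that $L-L=2L$.
\end{proof}

\section{The parallelepiped lemma}

In this section and the next, $K$ is convex, $\alpha_i=\QQ_K(X_i)$, and $(X_i')$ is an independent copy of $(X_i)$.

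\begin{lemma}\label{cube}
Let $W$ be independent of $(X_j,X_j')_{j\le r}$. Let $\mathcal I$ be the event that $W+\xi_1+\cdots+\xi_r\in K$ for at least $7/8$ of the $2^r$ ways of choosing each $\xi_j$ to be $X_j$ or $X_j'$. Then
$$\pr(\mathcal I)\le2\,\alpha_1\cdots\alpha_r\,\QQ_K(W).$$
\end{lemma}

\begin{proof}
For $1\le k\le r$ put
$$Z_k=W+\sum_{j<k}X_j+X_k'+\sum_{k<j\le r}\frac{X_j+X_j'}2,$$
and let $\mathcal E$ be the event that $Z_1,\ldots,Z_r$ and $W+X_1+\cdots+X_r$ all lie in $K$. The vector $X_k'$ appears with coefficient $1$ in $Z_k$. It does not appear in $Z_{k+1},\ldots,Z_r$ or in the last sum. Integrating out $X_1',\ldots,X_r'$ in this order gives
$$\pr(\mathcal E)\le\alpha_1\cdots\alpha_r\,\QQ_K(W).$$

It remains to show that $\pr(\mathcal E)\ge\pr(\mathcal I)/2$. Swap each pair $(X_j,X_j')$ independently with probability $1/2$. This changes neither the joint law nor the event $\mathcal I$. Fix an outcome in $\mathcal I$, so that only the swaps are random. Let $\beta_k$ be the proportion of sums outside $K$ among those with $\xi_j=X_j$ (after swapping) for all $j\le k$. Then $(\beta_k)$ is a non-negative martingale with $\beta_0\le1/8$. By Doob's inequality, with probability at least $1/2$ we have $\beta_k<1/4$ for all $k$.

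In that case $\beta_r=0$, that is, $W+X_1+\cdots+X_r\in K$. Moreover, consider the face given by the choices $X_1,\ldots,X_{k-1},X_k'$. The proportion of its vertices outside $K$ is $2\beta_{k-1}-\beta_k<1/2$. Hence two opposite vertices of this face lie in $K$ (they coincide if $k=r$). Their midpoint is $Z_k$, so $Z_k\in K$. Thus $\mathcal E$ occurs.
\end{proof}

\section{Proof of the main inequality}

Split $[n]$ into two parts $A$ and $B$, and put $q=\QQ_K(S_A)$. Let $\eps_j$ be uniform signs, independent of each other and of everything else. We write $\pr_\eps$ for probability over the signs alone. For $j\in B$ and $R\subset B$ define
$$Z=S_A+\sum_{i\in B}\frac{X_i+X_i'}2,\qquad V_j=\frac{X_j-X_j'}2,\qquad Y_R=\sum_{i\in R}\eps_iV_i,$$
$$L=(K-Z)\cap(Z-K),\qquad \rho=\pr_\eps(Y_B\in L).$$
The set $L$ is convex and symmetric. Let $S_n'=S_A+\sum_{j\in B}X_j'$. The pair $(Z+Y_B,Z-Y_B)$ has the law of $(S_n,S_n')$. Conditioning on $S_A$ and using the Cauchy--Schwarz inequality, we get
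\begin{equation}\label{square}
\pr(S_n\in K)^2\le\pr(S_n\in K,\ S_n'\in K)=\E\rho.
\end{equation}
By convexity,
\begin{equation}\label{centre}
\pr(\rho>0)\le\pr(Z\in K)\le q.
\end{equation}

Call a non-empty set $R\subset B$ \textbf{full} if $\pr_\eps(Z+Y_R\in K)\ge7/8$. Lemma \ref{cube} with $W=S_A+\frac12\sum_{j\in B\setminus R}(X_j+X_j')$ gives
\begin{equation}\label{full}
\pr(R\text{ is full})\le2q\prod_{j\in R}\alpha_j.
\end{equation}

\begin{lemma}\label{runs}
Let $B_1,\ldots,B_h$ be disjoint non-empty subsets of $B$. Call an interval $J\subset[h]$ full if $\bigcup_{i\in J}B_i$ is full, and let $\Gamma$ be the sum of $|J|(|J|+1)$ over all full intervals. Then
$$\rho^2\le\frac{8(h+1+\Gamma)}{(h+1)^2}.$$
\end{lemma}

\begin{proof}
Fix all $X_j$ and $X_j'$. Remove from $[h]$ its shortest non-empty initial interval that is not full, and repeat for as long as possible. Suppose that $m$ intervals are removed, and let $R_1,\ldots,R_m$ be the corresponding subsets of $B$.

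The vectors $Y_{R_l}$ are independent and symmetric, and each lies outside $L$ with probability more than $1/8$. Let $N$ be the number of them outside $L$. Multiply each $Y_{R_l}$ by a new independent sign, which does not change the law of $Y_B$. Condition on everything except the new signs of the $N$ vectors outside $L$. By Lemma \ref{norm} and Theorem \ref{kleitman}, the sum lies in $L$ with conditional probability at most $(N+1)^{-1/2}$. Since $N$ dominates a binomial variable with parameters $m$ and $1/8$,
$$\rho^2\le\E_\eps\frac1{N+1}\le\frac8{m+1}.$$

Now delete the last element of each removed interval. Together with the final remainder, this leaves $m+1$ disjoint intervals, each empty or full. Their lengths $d_l$ satisfy $\sum(d_l+1)=h+1$. Therefore
$$(h+1)^2\le(m+1)\sum(d_l+1)^2\le(m+1)(h+1+\Gamma).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $\lambda(R)=\sum_{i\in R}(1-\alpha_i)$ and $\lambda=\lambda([n])$. Choose greedily disjoint sets $B_1,\ldots,B_h\subset B$ with $1\le\lambda(B_i)<2$, until the remainder has weight less than $1$. Then $h+1\ge\lambda(B)/2$. By \eqref{full}, an interval of length $d$ is full with probability at most $2qe^{-d}$. Hence
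$$\E\Gamma\le2qh\sum_{d\ge1}d(d+1)e^{-d}\le6qh.$$
Lemma \ref{runs} and \eqref{centre} give $\E\rho^2\le56q/(h+1)$. Also $(\E\rho)^2\le q\,\E\rho^2$ by \eqref{centre}. Applying \eqref{square} to all translates of $K$, we obtain
\begin{equation}\label{recursion}
\QQ_K(S_n)^4\le\frac{112\,\QQ_K(S_A)^2}{\lambda(B)}.
\end{equation}

We show by induction on $n$ that $\lambda\QQ_K(S_n)^2\le450$. This is trivial if $\lambda\le450$. Otherwise choose $A$ with $|\lambda(A)-\lambda/2|\le1/2$. Both parts are non-empty, so \eqref{recursion} and the induction hypothesis give
$$\QQ_K(S_n)^4\le\frac{112\cdot450}{\lambda(A)\lambda(B)}\le\frac{448\cdot450}{\lambda^2-1}\le\frac{450^2}{\lambda^2}.$$
As $\sqrt{450}<22$, the theorem follows.
\end{proof}

\section{The merging argument}

We need two lemmas. The first is a form of the well-known bound on the sum of the squared influences of a monotone function.

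\begin{lemma}\label{bessel}
Let $W_1,\ldots,W_m$ be independent real random variables, let $b\in\R$, and put $p_l=\pr\big(\sum_kW_k\ge b\mid W_k,\ k\ne l\big)$. Then $\sum_l\big(\E\,p_l(1-p_l)\big)^2\le1/12$.
\end{lemma}

\begin{proof}
Write each $W_l$ as a non-decreasing function of $U_l$, where the $U_l$ are independent and uniform on $(0,1)$. Let $\phi$ be the indicator of $\sum_kW_k\ge b$. Given the other variables, $\phi=\one\{U_l>1-p_l\}$ almost surely. So $\E\,\phi\,(U_l-\frac12)=\frac12\E\,p_l(1-p_l)$. The variables $\sqrt{12}(U_l-\frac12)$ are centred and orthonormal, and $\Var\phi\le1/4$. Now apply Bessel's inequality.
\end{proof}

The second lemma is proved in the Appendix. For a tuple $\xi$ of vectors, $\Sigma\xi$ denotes their sum.

\begin{lemma}\label{coupling}
Let $\xi$ be a random element of $\V^r$ with $\QD(\Sigma\xi)\le\eta$, and let $0\le d<1$. There is a random triple $(\xi^-,\xi^+,f)$ in which $\xi^-$ and $\xi^+$ both have the law of $\xi$, and $f$ is drawn from a countable set of linear functionals of norm at most $1$, such that
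$$\pr\big(f(\Sigma\xi^+)-f(\Sigma\xi^-)>d\big)\ge1-\eta.$$
\end{lemma}

Let $\mu$ be the law of $(X_1,\ldots,X_n)$, and let $\E_R$ denote integration over the coordinates in $R$. For $a>0$, call a set $H\subset\V^n$ \textbf{$(R,a)$-thin} if $\E_R\one_H\le a$ everywhere.

\begin{proposition}\label{merge}
Suppose that $\QD(X_i)\le1/25$ for all $i$ and that $d=\diam K<1$. Let $F=\{x\in\V^n:\Sigma x\in K\}$ and $P=\mu(F)$. If for each $i$ the set $F$ has an $(\{i\},a_i)$-thin subset of measure $\theta_iP$, then
$$P^2\sum_{i=1}^n\frac{\theta_i^4}{a_i^2}\le C.$$
\end{proposition}

\begin{proof}
Assume that $P>0$. For non-empty $R\subset[n]$ let $\psi(R)$ be the supremum of $\theta^4P^2/a^2$ over all $\theta$ and $a$ such that $F$ has an $(R,a)$-thin subset of measure $\theta P$. Since $\theta P\le a$ for such a subset, $0<\psi(R)\le1$.

Choose a partition $R_0,\ldots,R_m$ of $[n]$, with any number of parts, that maximizes $\sum_l\psi(R_l)$. It suffices to bound this maximum. Label the parts so that $\psi(R_0)$ is the smallest value. By maximality,
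\begin{equation}\label{maximal}
\psi(R_0\cup R_l)\le\psi(R_0)+\psi(R_l)\le2\psi(R_l)\qquad(1\le l\le m).
\end{equation}
From now on the symbols $\theta_l,a_l$ refer to the parts. For $l\ge1$ choose an $(R_l,a_l)$-thin set $F_l\subset F$ of measure $\theta_lP$ such that
$$\theta_l^2t_l^2\ge0.95\,\psi(R_l),\qquad\text{where }t_l=\theta_lP/a_l\le1.$$
We must show that $\sum_{l\ge1}\theta_l^2t_l^2\le C$.

\medskip
\emph{Step 1: two distant sections overlap.} Put $g_l=a_l^{-1}\E_{R_l}\one_{F_l}$ and $\bar g_l=\E_{R_0}g_l$. These functions take values in $[0,1]$ and have mean $t_l$. The set $F_l\cap\{\bar g_l\le0.55\}$ is $(R_0\cup R_l,\,0.55a_l)$-thin. If its measure is $u\theta_lP$, then \eqref{maximal} gives $0.95u^4\le2\cdot0.55^2$, so $u\le0.9$. Thus
\begin{equation}\label{saturated}
\int\bar g_l\,\one\{\bar g_l>0.55\}\,d\mu\ge t_l/10.
\end{equation}

Apply Lemma \ref{coupling} to $(X_i)_{i\in R_0}$ with $\eta=0.04$, taking the triple independent of the remaining $X_i$. Let $G$ be the event $f(\Sigma\xi^+)-f(\Sigma\xi^-)>d$. Let $\omega^\pm\in\V^n$ consist of $\xi^\pm$ on $R_0$ and of the $X_i$ elsewhere. Both $\omega^-$ and $\omega^+$ have law $\mu$. We have
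$$\one_G\min\{g_l(\omega^-),g_l(\omega^+)\}\ge g_l(\omega^-)+g_l(\omega^+)-1-\one_{G^c}.$$
The average of the right-hand side over the triple is at least $2\bar g_l-1.04$, which exceeds $\bar g_l/10$ when $\bar g_l>0.55$. The left-hand side is non-negative, so \eqref{saturated} yields
\begin{equation}\label{overlap}
\E\,\one_G\min\{g_l(\omega^-),g_l(\omega^+)\}\ge t_l/100.
\end{equation}

\emph{Step 2: overlap forces influence.} Let $\pr^*$ denote conditional probability given the triple. Put $W_l=f(S_{R_l})$ and $\delta_l=\theta_l/1000$. Call a real number $w$ \emph{outlying} for $l$ if $\pr^*(W_l\le w)<\delta_l/2$ or $\pr^*(W_l\ge w)<\delta_l/2$. Let $O_l$ be the event that $W_l$ is outlying for $l$. Under $\pr^*$ these events are independent and $\pr^*(O_l)\le\delta_l$. Call $l$ \emph{regular} if for both signs
\begin{equation}\label{regular}
\pr(\omega^\pm\in F_l,\ O_l)\le3\delta_lP.
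\end{equation}

Let $\mathcal G_l$ be the $\sigma$-field generated by the triple and the $X_i$ with $i\notin R_0\cup R_l$. Define
$$h_l^\pm=a_l^{-1}\pr(\omega^\pm\in F_l,\ O_l^c\mid\mathcal G_l)\le g_l(\omega^\pm).$$
For regular $l$ we have $\E\big(g_l(\omega^\pm)-h_l^\pm\big)\le0.003t_l$. By \eqref{overlap}, the $\mathcal G_l$-measurable event $G_l=G\cap\{h_l^->0,\ h_l^+>0\}$ then has probability at least $0.004t_l$.

Put $b=\inf_Kf$, so that $b\le f\le b+d$ on $K$. Consider the inequality
\begin{equation}\label{halfspace}
f(\Sigma\xi^-)+W_1+\cdots+W_m\ge b,
\end{equation}
and let $p_l$ be its conditional probability given $\mathcal G_l$. Suppose that $G_l$ occurs. Since $h_l^->0$, there is a non-outlying value of $W_l$ for which \eqref{halfspace} holds. Since $h_l^+>0$, there is a non-outlying value of $W_l$ for which $f(\Sigma\xi^+)+\sum_kW_k\le b+d$. For this value \eqref{halfspace} fails, because $G$ occurs. Hence $\delta_l/2\le p_l\le1-\delta_l/2$ on $G_l$. For regular $l$ we get
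$$\E\,p_l(1-p_l)\ge0.004\,t_l\,\delta_l/4=10^{-6}\theta_lt_l.$$
Lemma \ref{bessel} under $\pr^*$, followed by Jensen's inequality, gives
$$\sum_{l\text{ regular}}\theta_l^2t_l^2\le10^{12}/12.$$

\emph{Step 3: irregular parts contribute little.} Fix a sign and write $\omega$ for the corresponding $\omega^\pm$. For $t\in(0,1]$ let $I$ be the set of those $l$ with $t_l\ge t$ for which \eqref{regular} fails with this sign. Suppose that $I$ is non-empty, and put
$$s=\sum_{l\in I}\delta_l,\qquad N_l=\sum_{k\in I\setminus\{l\}}\one_{O_k}.$$
Under $\pr^*$ the mean and the variance of $N_l$ are at most $s$, so $\pr(N_l>2s)\le1/s$. As $N_l$ is $\mathcal G_l$-measurable and $F_l$ is thin, for $l\in I$ we have
$$\pr(\omega\in F_l,\ N_l>2s)\le\frac{a_l}s\le\frac{1000\,\delta_lP}{ts}.$$
At most $2s+1$ of the events $O_l\cap\{N_l\le2s\}$, $l\in I$, can occur at once, and each $F_l$ lies in $F$. Consequently
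$$3sP\le\sum_{l\in I}\pr(\omega\in F_l,\ O_l)\le(2s+1)P+1000P/t,$$
so $s\le1001/t$. Taking both signs into account, the sum of $\theta_l$ over all irregular $l$ with $t_l\ge t$ is at most $C/t$. Hence
$$\sum_{l\text{ irregular}}\theta_l^2t_l^2\le\sum_{l\text{ irregular}}\theta_l\int_0^{t_l}2t\,dt\le\int_0^12t\cdot\frac Ct\,dt=2C.\qedhere$$
\end{proof}

\section{Proofs of the bounds of Kesten type}

\begin{proof}[Proof of Theorem \ref{diam}]
Assume that $\alpha_1\le\cdots\le\alpha_n$ and put $\Lambda=550^2$. Cut $[n]$ into consecutive groups $R_1,\ldots,R_m$, each with $\sum(1-\alpha_i)\in[\Lambda,\Lambda+1)$, and possibly one last group with a smaller sum. Let $a_l$ be the least $\alpha_i$ in the $l$-th group.

Passing to the closed convex hull preserves diameters, so Theorem \ref{main} gives $\QD(S_{R_l})\le22/550=1/25$ for $l\le m$. Also $\QD(S_{R_l})\le a_l$. Proposition \ref{merge}, applied to $S_{R_1},\ldots,S_{R_m}$ with all $\theta_l=1$, yields
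$$\QD(S_n)^2\sum_{l\le m}a_l^{-2}\le C.$$
If the last group is present, then $\QD(S_n)^2a_{m+1}^{-2}\le1$. It remains to note that $\sum_i(1-\alpha_i)\alpha_i^{-2}\le(\Lambda+1)\sum_la_l^{-2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $\alpha\ge1/2$ we have $\Var T(\alpha)=(1-\alpha)/2$, and for $\alpha\le1/2$ we have $|T(\alpha)|\le1/(2\alpha)$. So the variance of $\sum_iT_i(\alpha_i)$ is at most $\sigma^2=\sum_i(1-\alpha_i)\alpha_i^{-2}$. By Chebyshev's inequality and the pigeonhole principle, the right-hand side of \eqref{sharp} is at least $1/(C(1+\sigma))$. By Theorem \ref{diam}, the left-hand side is at most $\min\{1,C/\sigma\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
Let $r=\max\{1250,\lceil\log_2(1/\alpha)\rceil\}$. We show that if $n\ge32r$, then for some $A$ with $n/2\le|A|<n$,
\begin{equation}\label{recursion2}
\QQ_K(S_n)^2\le C_1\alpha\sqrt{r/n}\;\QQ_K(S_A).
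\end{equation}
Since always $\QQ_K(S_n)\le\alpha$, induction then gives $\QQ_K(S_n)\le\max\{\sqrt{32},\sqrt2\,C_1\}\,\alpha\sqrt{r/n}$, as required.

Put $m=\lfloor n/(2r)\rfloor\ge16$ and $h=mr$. Let $B$ be a union of disjoint groups $R_1,\ldots,R_m$ of size $r$, and let $A$ be its complement. We use the notation of Section 4, taking the singletons of $B$ as the sets $B_i$ in Lemma \ref{runs}. By \eqref{full},
\begin{equation}\label{gamma}
\E\Gamma\le2qh\sum_{d\ge1}d(d+1)\alpha^d\le32\alpha qh.
\end{equation}
Fix values of the $X_j$ and $X_j'$ with $\rho>0$, and define
$$g_l=\pr_\eps(Y_B\in L\mid\eps_j,\ j\notin R_l),\qquad\theta_l=\pr_\eps(g_l\le64\alpha\mid Y_B\in L).$$
At least one of the following cases holds.

\emph{Case 1: more than $h/4$ singletons are full.} Then $\Gamma\ge h/2$, and Lemma \ref{runs} gives $\rho^2\le40\Gamma/h^2\le80\Gamma^2/h^3$. So $\rho\le9\Gamma h^{-3/2}$.

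\emph{Case 2: at most $h/4$ singletons are full and $\sum_l\theta_l\ge3m/4$.} If $\{j\}$ is not full, then $V_j\notin L$. At least $m/2$ groups contain $625$ or more such indices, and we call these groups good. Let $D$ be the set of values of $Y_B$ that lie in $L$. By Lemma \ref{norm} and Theorem \ref{kleitman}, there is a norm on the span of the $V_j$ for which $\diam D<1$ and $\QD(Y_{R_l})\le1/25$ for all good groups.

Merge all the groups that are not good into one good group. Apply Proposition \ref{merge} to the resulting sums and the set $D$. For each unmerged good group use the thin set $\{Y_B\in L,\ g_l\le64\alpha\}$, and for the merged group use the empty set. The sum of $\theta_l$ over the unmerged good groups is at least $3m/4-m/2-1\ge m/8$. By H\"older's inequality the sum of their fourth powers is at least $m/8^4$. Hence $\rho\le C\alpha/\sqrt m$.

\emph{Case 3: $\sum_l\theta_l<3m/4$.} Then $\rho\le\frac4m\sum_l\pr_\eps(Y_B\in L,\ g_l>64\alpha)$.

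Adding the three bounds and using \eqref{centre} and \eqref{gamma}, we find
\begin{equation}\label{three}
\E\rho\le\frac{C\alpha q}{\sqrt m}+\frac4m\sum_{l=1}^m\pr(Y_B\in L,\ g_l>64\alpha).
\end{equation}
Let $u_l$ be the proportion of subsets $I\subset R_l$ with $S_n+\sum_{j\in I}(X_j'-X_j)\in K$. Swapping $X_j$ and $X_j'$ whenever $\eps_j=-1$ shows that
$$\pr(Y_B\in L,\ g_l>64\alpha)\le\pr(S_n\in K,\ S_n'\in K,\ u_l>64\alpha).$$
Given $X_1,\ldots,X_n$, the $u_l$ are independent and have means at most $2^{-r}+\alpha\le2\alpha$. So each exceeds $64\alpha$ with conditional probability at most $1/32$. Let $H$ be the number of $l\ge2$ with $u_l>64\alpha$. By Chebyshev's inequality, $H>m/16$ with conditional probability at most $32/m$. Neither $H$ nor $S_n$ involves the $X_j'$ with $j\in R_1$. Integrating these out first gives
$$\pr(S_n\in K,\ S_n'\in K,\ H>m/16)\le32\alpha q/m.$$
If $H\le m/16$, then $u_l>64\alpha$ for at most $m/8$ indices $l$. So the last term of \eqref{three} is at most $\frac12\E\rho+128\alpha q/m$. Thus $\E\rho\le C\alpha q/\sqrt m$, and \eqref{recursion2} follows by applying \eqref{square} to the translates of $K$.
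\end{proof}

\section{The examples and an open problem}

In both examples $\Omega$ is a disjoint union of finite sets $\Omega_1,\ldots,\Omega_n$. The space is $\R^\Omega$ with basis $(e_x)$, and $X_i$ is uniform on $\{e_x:x\in\Omega_i\}$. For $\omega\in\prod_i\Omega_i$ put $v(\omega)=\sum_ie_{\omega_i}$.

\begin{proof}[Proof of Theorem \ref{examples}(i)]
Let $p=k+1$, and let $\Omega_1,\Omega_2,\Omega_3$ be copies of $\Z_p\setminus\{0\}$. Put
$$D=\{v(\omega):\omega_1+\omega_2+\omega_3=1\}.$$
Of the $k^2$ pairs $(\omega_1,\omega_2)$, exactly $k-1$ have sum $1$. So $|D|=k^2-k+1$.

We claim that $e_x-e_{x'}\notin\conv D-\conv D$ for distinct $x,x'\in\Omega_1$. Otherwise there are two random solutions $\omega,\omega'$ of the equation with $\E v(\omega)-\E v(\omega')=e_x-e_{x'}$. Then $\omega_1=x$ and $\omega_1'=x'$ almost surely, while $\omega_i$ and $\omega_i'$ have the same law for $i=2,3$. Since $\omega_2=1-x-\omega_3$ and $\omega_2'=1-x'-\omega_3'$, the law of $\omega_2$ is invariant under translation by $x-x'$. It is therefore uniform on $\Z_p$, which contradicts $\omega_2\ne0$.

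The same holds for $\Omega_2$ and $\Omega_3$. Lemma \ref{norm} now provides a norm for which $\diam D<1$ and the values of each $X_i$ are at mutual distances at least $1$. Thus $\QD(S_3)\ge|D|/k^3$. Finally, for even $k$ the largest coefficient of $(1+z+\cdots+z^{k-1})^3$ is $3k^2/4$, and $|D|-3k^2/4=(k/2-1)^2>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{examples}(ii)]
Let $\eta=1/(2n^2)$. Choose an integer $\ell_0\le Cn^3\log n$ such that $2\ell^ne^{-\eta\ell}\le1$ for all $\ell\ge\ell_0$. Choose a prime $p$ with $(\ell_0+2)!<p\le2(\ell_0+2)!$, and put $\alpha=1/p\ge e^{-Cn^4}$.

Let each $\Omega_i$ be a copy of $\Z_p\times[M]$, where $M$ is large. We call the first coordinate of a point its residue. Join each pair of points from different sets $\Omega_i$ by an edge, independently with probability $\eta$. With positive probability both of the following hold.
\begin{enumerate}
\item[(a)] At least half of the tuples $\omega$ whose residues sum to zero contain no edge.
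\item[(b)] For every $i$, every $c\in\Z_p$ and every $J\subset\Omega\setminus\Omega_i$ with $|J|\le p$, at most $2Me^{-\eta|J|}$ points of $\Omega_i$ with residue $c$ have no neighbour in $J$.
\end{enumerate}
Indeed, (a) has probability at least $1/2$ by Markov's inequality. Property (b) consists of polynomially many conditions in $M$, each of which fails with exponentially small probability by Hoeffding's inequality.

Fix such a graph. Let $F$ be the set of tuples that contain no edge and whose residues sum to zero, and put $K_0=\conv\{\pm v(\omega):\omega\in F\}$. By (a), $\pr(S_n\in K_0)\ge\alpha/2$. We claim that for every $i$ and every $s\in\R^\Omega$ the set
$$U=\{x\in\Omega_i:e_x+s\in K_0\}$$
has at most $M$ elements.

We may assume that $|U|\ge3$. Let $s'$ be the restriction of $s$ to $\Omega_i$. For $x\in U$ we have $\|e_x+s'\|_1\le1$, and hence $|s'(x)|\ge\|s'\|_1/2$. As this holds at three points, $s'=0$. So for $x\in U$ the vector $e_x+s$ is a convex combination of vectors $v(\omega)$ with $\omega\in F$ and $\omega_i=x$. Let $J$ be the support of $s$. It follows that no point of $U$ has a neighbour in $J$, and that at most $|J|^{n-1}$ residues occur in $U$.

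If $\ell_0<|J|\le p$, then (b) gives $|U|\le2M|J|^ne^{-\eta|J|}\le M$. If $|J|>p$, then (b) applied to $p$ points of $J$ gives $|U|\le2Mpe^{-\eta p}\le M$.

Suppose finally that $|J|\le\ell_0$, and let $x,x'\in U$ be distinct. Then $e_x-e_{x'}$ is a linear combination of $0$--$1$ vectors $v(\omega)$, $\omega\in F$, supported in $J\cup\{x,x'\}$. By Cramer's rule, $N(e_x-e_{x'})$ is an integer combination of these vectors for some integer $1\le N\le(\ell_0+2)!<p$. The homomorphism $\Z^\Omega\to\Z_p$ that sends each $e_y$ to the residue of $y$ vanishes on these vectors. So $x$ and $x'$ have the same residue, and again $|U|\le M$.

By compactness, the claim remains true when $K_0$ is replaced by a sufficiently small closed Euclidean neighbourhood $K$. This set is the unit ball of a norm, and $\QQ_K(X_i)\le M/(pM)=\alpha$.
\end{proof}

Part (i) shows that three summands of small concentration can have a sum that is almost as concentrated as each of them. We know of no worse example, which suggests the following sharp version of Theorem \ref{diam}. By part (i), the constant $1/3$ could not be increased.

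\begin{conjecture}
In every separable normed space,
$$\QD(S_n)^{-2}-1\ \ge\ \frac13\sum_{i=1}^n\big(\QD(X_i)^{-2}-1\big).$$
\end{conjecture}

\section{Appendix}

Here we prove Lemma \ref{coupling}. Choose $\delta>0$ with $d+4\delta<1$. Partition $\V$ into countably many sets $D_k$ of diameter at most $\delta$, and pick $c_k\in D_k$. Let $w_k=\pr(\Sigma\xi\in D_k)$. When $w_k>0$, let $\nu_k$ be the law of $\xi$ given $\Sigma\xi\in D_k$.

Go through the pairs $\{k,l\}$ with $\|c_k-c_l\|>d+2\delta$ in some order, starting with the weights $w_k$. At each pair, let $w_{kl}$ be the smaller of the two current weights and subtract it from both. Let $w_k'$ be the limiting weights. For each of these pairs $w_k'w_l'=0$. Hence the union of the sets $D_k$ with $w_k'>0$ has diameter at most $d+4\delta<1$, and so $\sum_kw_k'\le\eta$.

The triple is the following mixture. For each of the above pairs and each of its two orderings $(k,l)$, with probability $w_{kl}$ draw $\xi^-$ from $\nu_k$ and $\xi^+$ from $\nu_l$. In this case let $f$ be a fixed functional of norm $1$ with $f(c_l-c_k)=\|c_l-c_k\|$, so that $f(\Sigma\xi^+)-f(\Sigma\xi^-)>d$. For each $k$, with probability $w_k'$ draw both $\xi^-$ and $\xi^+$ from $\nu_k$ and put $f=0$. Since $w_k=w_k'+\sum_lw_{kl}$, both $\xi^-$ and $\xi^+$ have the law of $\xi$. \hfill$\square$

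\end{document}
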